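\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sft}{\widetilde{\mathrm{SL}_2(\R)}}
\newcommand{\PSL}{\mathrm{PSL}(2;\C)}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\HV}{\mathrm{HV}}
\newcommand{\CSV}{\mathrm{CSV}}
\newcommand{\CHV}{\mathrm{CHV}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

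\title[Growth of virtual representation volumes]{The growth of virtual representation volumes of $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the hyperbolic volume and the Seifert volume can grow in the finite covers of a closed orientable $3$-manifold. For the hyperbolic volume, the rate is exactly the simplicial volume. This answers a question of Derbez, Liu, Sun and Wang. For the Seifert volume, the growth is zero, linear, cubic or exponential, and we characterize each case topologically. In the linear case we give a closed formula for the rate. The same growth is attained by the degrees of maps from the covers onto any given Seifert geometric manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A representation volume is the largest volume that a $3$-manifold can acquire from an action of its fundamental group on a model geometry. For a single manifold these numbers are erratic, and they often vanish. We show that they obey simple laws once all finite covers are considered together.

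We begin with notation. Manifolds and covers are connected unless stated otherwise. Let $M$ be a closed oriented $3$-manifold. Its \emph{hyperbolic volume} $\HV(M)$ and its \emph{Seifert volume} $\SV(M)$ are the largest absolute values of the volumes of representations of $\pi_1M$ in $\PSL$ and in $\mathrm{Iso}_e\Sft$, respectively. Both are finite, and both have the \emph{domination property} \cite{BG1,BG2,Re}: for every map $f\colon M\to N$,
\begin{equation}\label{domination}
\HV(M)\geq|\deg f|\cdot\HV(N),\qquad \SV(M)\geq|\deg f|\cdot\SV(N).
\end{equation}
Neither is multiplicative under finite covers. For this reason Derbez, Liu, Sun and Wang \cite{DLSW} introduced the \emph{covering volumes}
$$\CHV(M)=\sup_{M'}\frac{\HV(M')}{[M':M]},\qquad \CSV(M)=\sup_{M'}\frac{\SV(M')}{[M':M]},$$
where $M'$ runs over the finite covers of $M$. By (\ref{domination}) the ratios do not decrease on passing to further covers, so $\CHV$ and $\CSV$ are multiplicative.

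We write $v_3\|M\|$ for the \emph{simplicial volume}. It is the total volume of the hyperbolic pieces of $M$ \cite{So}. A manifold is \emph{Seifert geometric} if it carries the $\Sft$ geometry. The following facts are known.

\begin{theorem}\label{known}
Let $M$ be a closed orientable prime $3$-manifold.
\begin{enumerate}
\item $\CHV(M)\leq v_3\|M\|$, and $\CHV(M)>0$ if $\|M\|>0$ \cite{Re,DLW1}.
\item $\CSV(M)=0$ if and only if $M$ carries one of the six geometries other than $\mathbf H^3$ and $\Sft$ \cite{DW,DLW1,Su1,DLSW}.
\item $\CSV(M)=+\infty$ if $\|M\|>0$ \cite{DLSW}.
\item Among non-geometric graph manifolds, $\CSV$ takes both finite and infinite values \cite{DLW2}.
\end{enumerate}
\end{theorem}

The general problem of estimating the growth of the two volumes in finite covers was posed in \cite[Section 8]{DLW1}, and it is the subject of \cite{DLSW}. Two specific forms of it appear in \cite[Section 6]{DLSW} and in the introduction of \cite{DLW2}.

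\begin{problem}\label{prob-hyp}
Does $\CHV$ coincide with the simplicial volume?
\end{problem}

\begin{problem}\label{prob-seif}
Which topological property separates the graph manifolds of finite $\CSV$ from those of infinite $\CSV$?
\end{problem}

We solve both. The first main result answers Problem \ref{prob-hyp}.

\begin{theorem}\label{main-hyp}
For every closed orientable $3$-manifold $M$,
$$\CHV(M)=v_3\|M\|.$$
\end{theorem}

After passing to one fixed finite cover, the limit is in fact reached along every exhausting tower of regular covers of a mixed manifold (Proposition \ref{tower}). In general it is not attained by any single cover (Proposition \ref{not-attained}).

For the Seifert volume, consider the growth function
$$G_M(d)=\max\{\SV(M')\,:\,[M':M]\leq d\}.$$
We call a function $G$ \emph{linear} if $G(d)/d$ has a positive finite limit. We call it \emph{cubic} if $cd^3\leq G(d)\leq Cd^3$, and \emph{exponential} if $e^{cd}\leq G(d)\leq e^{Cd}$, for some $c,C>0$ and all large $d$. A \emph{multitwist} is a product of nonzero powers of Dehn twists along a nonempty family of disjoint, non-parallel, essential curves in a closed oriented surface of genus at least two. It is \emph{one-signed} if all the exponents have the same sign.

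\begin{theorem}\label{main-seif}
For a closed orientable prime $3$-manifold $M$, exactly one of the following holds.
\begin{enumerate}
\item $M$ carries a geometry other than $\mathbf H^3$ and $\Sft$. Then $G_M$ is zero.
\item $M$ is Seifert geometric, or $M$ is a non-geometric graph manifold and no finite cover of $M$ contains a closed embedded $\pi_1$-injective surface of negative Euler characteristic. Then $G_M$ is linear.
\item $M$ is finitely covered by the mapping torus of a one-signed multitwist. Then $G_M$ is cubic.
\item $M$ is none of the above. Then $G_M$ is exponential.
\end{enumerate}
For a connected sum, the growth type is the fastest one among the prime factors.
\end{theorem}

In particular, the property asked for in Problem \ref{prob-seif} is the absence of virtually embedded surfaces of higher genus.

The rate in the linear case can be computed. Every non-geometric graph manifold is finitely covered by a \emph{standard} one (Subsection \ref{sub-standard}), so it suffices to treat those. A standard graph manifold has pieces $\Sigma_v\times S^1$ with charges $k_v\in\Q$. On each JSJ torus $T_e$ the two fibers have intersection number $b_e\neq0$. Let $V_+$ and $V_-$ be the sets of pieces of positive and of negative charge. Let $H_\pm$ be the symmetric matrix indexed by $V_\pm$ with entries
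\begin{equation}\label{H}
(H_\pm)_{vv}=|k_v|,\qquad (H_\pm)_{vw}=-\sum_{e\textrm{ joins }v,w}\frac1{|b_e|}\quad(v\neq w).
\end{equation}
Let $\chi_\pm$ be the vector with entries $\chi_v=-\chi(\Sigma_v)$ for $v\in V_\pm$.

\begin{theorem}\label{main-formula}
Let $M$ be a standard graph manifold. If no charge vanishes and both $H_+$ and $H_-$ are positive definite, then
$$\CSV(M)=4\pi^2\max\left\{\la\chi_+,H_+^{-1}\chi_+\ra,\ \la\chi_-,H_-^{-1}\chi_-\ra\right\}.$$
Otherwise $\CSV(M)=+\infty$.
\end{theorem}

Here an empty matrix is positive definite and contributes zero. The closest earlier results are in \cite{DLW2}. They give an upper bound for strictly diagonally dominant graph manifolds, and the exact value when the JSJ graph is a cycle with constant charges and intersection numbers.

A main use of representation volumes is to bound mapping degrees. Our last theorem says that the bound given by the Seifert volume is virtually sharp. Let $D_{M,N}(d)$ be the largest absolute degree of a map $M'\to N$, over all covers with $[M':M]\leq d$.

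\begin{theorem}\label{main-degree}
Let $M$ be a closed orientable prime $3$-manifold, and let $N$ be closed and Seifert geometric. Then $D_{M,N}$ has the same growth type as $G_M$. In the linear case,
$$\lim_{d\to\infty}\frac{D_{M,N}(d)}{d}=\frac{\CSV(M)}{\SV(N)}.$$
\end{theorem}

Let us describe the proofs. The construction of \cite{DLW1} puts a Dehn filling representation on some elevations of a hyperbolic piece, and cyclic representations on all other pieces. The other pieces contribute no volume. To prove Theorem \ref{main-hyp} we must use all the hyperbolic pieces at once. Their complete structures never agree along a common torus, and the two deformation spaces meet transversely there. We translate one of them by a small character of finite order. The intersection persists, and the character becomes trivial in a finite cover. Thus nearly complete structures on all the pieces can be glued in that cover.

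For graph manifolds we start from the formula of Derbez, Liu and Wang \cite{DLW2}, which expresses the volume of a representation as a quadratic form on the JSJ graph. We estimate this form on all finite covers simultaneously. In the cubic case it is a graph Laplacian, and the exponent $3$ comes from the Green function of a long path. In the exponential case it is degenerate on a configuration which leaves some tori unused. We use those tori to connect copies of the configuration into a chain along which the winding of the fibers doubles. Manifolds of positive simplicial volume inherit exponential growth from graph manifolds, through Sun's virtual domination theorem \cite{Su2}.

Section \ref{Sec-prelim} collects the results that we quote. Theorem \ref{main-hyp} is proved in Section \ref{Sec-hyp}. Section \ref{Sec-maps} constructs covers and maps with controlled degrees, and Section \ref{Sec-growth} proves Theorems \ref{main-seif}, \ref{main-formula} and \ref{main-degree}. Section \ref{Sec-covering} contains consequences and questions.

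\section{Preliminaries}\label{Sec-prelim}

In this section we recall the facts about finite covers and representation volumes that are needed later.

\subsection{Standard manifolds}\label{sub-standard}
Let $M$ be closed, oriented, irreducible and non-geometric. It is a \emph{graph manifold} if all its geometric pieces are Seifert fibered, and it is \emph{mixed} otherwise. We call $M$ \emph{standard} if it has the following three properties.
\begin{itemize}
\item The geometric decomposition involves no Klein bottle.
\item No piece is adjacent to itself.
\item Each Seifert piece is $\Sigma\times S^1$, with $\Sigma$ orientable of genus at least two.
\end{itemize}
Every such $M$ has a standard finite cover; see \cite{He,LW} and \cite[Proposition 4.2]{DLW1}. Finite covers of standard manifolds are standard. The group $\pi_1M$ is residually finite \cite{He}.

A cover is \emph{$k$-characteristic} if every elevation of every JSJ torus $T$ corresponds to the subgroup $kH_1(T;\Z)$. A standard graph manifold has such a finite cover for every $k$. Indeed, $\Sigma$ has a double cover which is trivial over the boundary. That surface has a $\Z/k$-cover in which the boundary curves have monodromy $\pm1$. Take the product with the $k$-fold cover of $S^1$, and glue suitable numbers of copies of the resulting pieces.

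\subsection{Hyperbolic volume of pieces}
Let $J$ be a compact oriented $3$-manifold bounded by tori. Tori have no bounded cohomology in positive degrees, so $H^3_b(J,\partial J)\cong H^3_b(J)$. A representation $\rho\colon\pi_1J\to\PSL$ pulls the bounded volume class back to this group. Following \cite{BBI}, we let $\vol(J,\rho)\in\R$ be the value of that class on $[J,\partial J]$. For closed manifolds this is the usual signed volume.

\begin{lemma}\label{relative}
The volume is multiplicative under finite covers and additive under cutting along tori. It vanishes if $J$ is Seifert fibered. If $J$ is hyperbolic, it is continuous in $\rho$ and is at most $\vol(J)$, with equality exactly for the conjugates of the oriented holonomy $\rho_0$.
\end{lemma}

\begin{proof}
Multiplicativity is naturality. If $\mathcal T$ is a union of tori in a closed manifold $M$, then $H^3_b(M,\mathcal T)\cong H^3_b(M)$, and $[M]$ maps to the sum of the relative fundamental classes of the pieces. This gives additivity. A Seifert piece has zero relative Gromov norm. The hyperbolic case is proved in \cite{BBI}.
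\end{proof}

Suppose that $J$ is hyperbolic, with boundary tori $T_1,\dots,T_m$. Up to conjugacy, $\rho_0$ makes $\pi_1T_i$ act on $\C$ by translations. This action is a class in $H^1(T_i;\C)$, defined up to a complex scalar and called the \emph{cusp shape}. It is a real linear isomorphism $H_1(T_i;\R)\to\C$. The orientation which it induces on $T_i$ is determined by the boundary orientation.

\begin{theorem}[{\cite[Section 5.8]{Th}, \cite[Section 4]{NZ}}]\label{deformation}
There are a neighborhood $U$ of $0$ in $\C^m$, a continuous family of representations $\rho_u\colon\pi_1J\to\PSL$ for $u\in U$ extending $\rho_0$, and holomorphic maps $z_i\colon U\to H^1(T_i;\C)$, with the following properties. The class $z_i(0)$ is the cusp shape. If $u_i\neq0$, then $\rho_u|\pi_1T_i$ is conjugate to the representation in which $\gamma$ acts on $\C$ as multiplication by $\exp\big(u_i\,z_i(u)(\gamma)\big)$.
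\end{theorem}

We shrink $U$ so that every $z_i(u)$ is a real linear isomorphism.

\subsection{Seifert volume of graph manifolds}
Let $M$ be a standard graph manifold, and let $V$ be the vertex set of its JSJ graph. Write $J_v=\Sigma_v\times S^1$ as an oriented product. Denote the genus of $\Sigma_v$ by $g_v$, and the oriented fiber by $f_v$.

Let $e$ be an edge joining $v$ to $w$, and orient $T_e$ as part of $\partial J_v$. The intersection number $b_e=f_v\cdot f_w$ is a nonzero integer, and it is symmetric in $v$ and $w$. The boundary curve $c_{v,e}$ of $\Sigma_v$ on $T_e$ satisfies
$$c_{v,e}=k_{v,e}\,f_v-\frac1{b_e}\,f_w\quad\textrm{in }H_1(T_e;\Q),\qquad k_{v,e}\in\frac1{b_e}\Z.$$
The \emph{charge} of $J_v$ is $k_v=\sum_e k_{v,e}$. Reversing the orientation of $M$ changes the signs of all $k_v$ and $b_e$.

A vector $x\in\R^V$ determines linear functionals $x_e$ on $H_1(T_e;\Q)$, by $x_e(f_v)=x_v$ and $x_e(f_w)=x_w$. The \emph{Euler operator} of \cite{DLW2} is the symmetric matrix $E$ given by
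\begin{equation}\label{Euler}
(Ex)_v=\sum_{e\ni v}x_e(c_{v,e})=k_vx_v-\sum_{e=vw}\frac{x_w}{b_e}.
\end{equation}

The translation number on $\Sft$ extends to a conjugation invariant function on $\mathrm{Iso}_e\Sft=\R\times_\Z\Sft$ which is the identity on the center $\R$. We call it the \emph{winding number}.

\begin{theorem}[Derbez--Liu--Wang \cite{DLW2}]\label{DLW-formula}
Let $\rho\colon\pi_1M\to\mathrm{Iso}_e\Sft$ be any representation, and let $\xi_v$ be the winding number of $\rho(f_v)$. Then
$$|\vol(M,\rho)|=4\pi^2\,|\la\xi,E\xi\ra|,\qquad\textrm{and}\qquad |(E\xi)_v|\leq\chi_v\ \textrm{ for all }v.$$
\end{theorem}

In \cite{DLW2} the JSJ graph is assumed to be simplicial. The statement above follows by pulling back to the cover of $M$ induced by a simplicial finite cover of the graph.

We also use two facts due to Brooks and Goldman. First, let $N$ be a circle bundle of Euler number $\eta\neq0$ over a closed oriented surface $S$ with $\chi(S)<0$. Then $\SV(N)=4\pi^2\chi(S)^2/|\eta|$. This value is attained by the holonomy, which sends the fiber to the central element $\pm\chi(S)/\eta$ \cite{BG2}. Secondly, for every closed oriented $3$-manifold $M$ there is a constant $C$ with
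\begin{equation}\label{exp-upper}
G_M(d)\leq e^{Cd};
\end{equation}
see \cite{BG1} and \cite[Section 6]{DLSW}.

\subsection{The Euler operator of a cover}
Let $M'\to M$ be a cover of degree $d$ of a standard graph manifold. We use primes for objects of $M'$, so that $v'$ lies over $v$ and $e'$ lies over $e$. Fibers carry the lifted orientations. Let $d_{v'}$, $d_{e'}$ and $a_{v'}$ be the degrees of the cover on $J_{v'}$, on $T_{e'}$ and on the fiber $f_{v'}$. For fixed $v'$ and $e$, the numbers $d_{e'}$ of the edges at $v'$ over $e$ add up to $d_{v'}$. The following formulas are well known; compare \cite{LW}.

\begin{lemma}\label{cover-formula}
We have $\chi_{v'}=d_{v'}\chi_v/a_{v'}$, \ $b_{e'}=a_{v'}a_{w'}b_e/d_{e'}$, and $k_{v'}=d_{v'}k_v/a_{v'}^2$.
\end{lemma}

\begin{proof}
The first two are immediate. The classes $a_{v'}[\partial\Sigma_{v'}]$ and the transfer of $[\partial\Sigma_v]$ agree modulo the fiber on each boundary torus. Both vanish in $H_1(J_{v'})$, where the fiber has infinite order. Hence their total coefficients of $f_v$ agree, which says that $a_{v'}^2k_{v'}=d_{v'}k_v$.
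\end{proof}

We rescale the coordinates by $\xi_{v'}=a_{v'}x_{v'}$. The form of $E'$ then becomes the form of the symmetric matrix
\begin{equation}\label{L}
(Lx)_{v'}=d_{v'}k_vx_{v'}-\sum_{e'=v'w'}\frac{d_{e'}}{b_e}\,x_{w'}=a_{v'}(E'\xi)_{v'}.
\end{equation}
Theorem \ref{DLW-formula} gives
\begin{equation}\label{upper}
\SV(M')\leq4\pi^2\sup\big\{|\la x,Lx\ra|\,:\,|(Lx)_{v'}|\leq d_{v'}\chi_v\textrm{ for all }v'\big\}.
\end{equation}

\section{The covering hyperbolic volume equals the simplicial volume}\label{Sec-hyp}

In this section we prove Theorem \ref{main-hyp}. The essential case is the following approximation statement.

\begin{proposition}\label{tower}
Let $M$ be a standard mixed manifold. Let $M_n\to M$ be a tower of finite regular covers with $\bigcap_n\pi_1M_n=\{1\}$. Then
$$\lim_{n\to\infty}\frac{\HV(M_n)}{[M_n:M]}=v_3\|M\|.$$
\end{proposition}

\subsection{Matching the hyperbolic pieces up to torsion}
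Apply Theorem \ref{deformation} to all the hyperbolic pieces of $M$. Collect the parameters into one vector $u$, with one coordinate for each cusp. For each JSJ torus $T$ adjacent to a hyperbolic piece, we define a holomorphic function $\Psi_T$ of $u$.
\begin{itemize}
\item Suppose that both sides of $T$ are hyperbolic, with parameters $u^\pm$ and shapes $z^\pm(u)$. Put
$$\Psi_T(u)=u^+z^+(u)-u^-z^-(u)\ \in H^1(T;\C).$$
\item Suppose that one side is hyperbolic, with parameter $u^+$ and shape $z^+(u)$, and that the other side is Seifert fibered with fiber $f$. Put
$$\Psi_T(u)=u^+z^+(u)(f)\ \in\C.$$
\end{itemize}

\begin{lemma}\label{transverse}
The map $\Psi=(\Psi_T)_T$ is a local biholomorphism at $0$, and $\Psi(0)=0$.
\end{lemma}

\begin{proof}
The differential at $0$ is block diagonal, with one block for each torus. In the first case the block is $(u^+,u^-)\mapsto u^+z^+(0)-u^-z^-(0)$. The two pieces induce opposite orientations on $T$, and hence so do $z^+(0)$ and $z^-(0)$. Multiplication by a complex number preserves orientation. Therefore these two classes form a basis of $H^1(T;\C)$. In the second case the block is multiplication by $z^+(0)(f)\neq0$.
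\end{proof}

Put $\Lambda_{T,n}=\pi_1T\cap\pi_1M_n$. Since the cover is regular, every elevation of $T$ corresponds to this sublattice of $H_1(T;\Z)$. Its index tends to infinity with $n$.

For a torus of the first kind, let $q_{T,n}\in H^1(T;\R)$ be a shortest nonzero class which is integral on $\Lambda_{T,n}$. The lattice of such classes has covolume tending to zero, so $q_{T,n}\to0$ by Minkowski's theorem. For a torus of the second kind, let $q_{T,n}=1/a$, where $a$ is the least positive integer with $f^a\in\Lambda_{T,n}$. Again $q_{T,n}\to0$.

By Lemma \ref{transverse}, for large $n$ there are parameters $u(n)$, tending to $0$, such that
\begin{equation}\label{shift}
\Psi_T(u(n))=2\pi i\,q_{T,n}\qquad\textrm{for all }T.
\end{equation}

No coordinate of $u(n)$ vanishes. This is clear at a torus of the second kind. At a torus of the first kind, suppose for instance that $u^+=0$. Then $u^-z^-(u)=-2\pi i\,q_{T,n}$ has real rank one. But $u^-z^-(u)$ has real rank zero or two, which is a contradiction. Hence Theorem \ref{deformation} describes the representation $\rho_{u(n)}$ on every cusp.

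\subsection{Proof of Proposition \ref{tower}}
We define a representation on each piece of $M_n$. On an elevation of a hyperbolic piece, take the restriction of $\rho_{u(n)}$.

Consider an elevation of a torus $T$ of the first kind. By (\ref{shift}), the characters $\exp(u^+z^+)$ and $\exp(u^-z^-)$ agree on $\Lambda_{T,n}$. So the representations from the two sides are conjugate on this torus.

On an elevation of a torus of the second kind, (\ref{shift}) shows that the representation from the hyperbolic side kills $f^a$. This is the fiber of the adjacent Seifert piece $\Sigma\times S^1$ of $M_n$. We define the representation on that piece as follows. It kills the fiber. It sends each boundary curve of $\Sigma$ facing a hyperbolic piece into the conjugacy class prescribed from the other side, and it sends the other boundary curves to the identity. Every element of $\PSL$ is a commutator, and $\Sigma$ has positive genus. So these values extend to a representation of $\pi_1\Sigma$.

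The representations of adjacent pieces are now conjugate on every JSJ torus. Conjugate them along a maximal tree of the JSJ graph, and send the stable letters of the other edges to conjugating elements. This gives a representation $\rho_n\colon\pi_1M_n\to\PSL$. By Lemma \ref{relative},
$$\frac{\vol(M_n,\rho_n)}{[M_n:M]}=\sum_{J\textrm{ hyperbolic}}\vol(J,\rho_{u(n)})\ \longrightarrow\sum_{J\textrm{ hyperbolic}}\vol(J)=v_3\|M\|.$$
The opposite inequality is Theorem \ref{known}(1). \qed

\subsection{Proof of Theorem \ref{main-hyp}}
Suppose first that $M$ is prime. If $M$ is hyperbolic or $\|M\|=0$, there is nothing to prove. If $M$ is mixed, apply Proposition \ref{tower} to a standard finite cover.

In general, let $P_1,\dots,P_s$ be the prime factors of $M$, and let $\epsilon>0$. Choose regular covers $P_i'\to P_i$ of degree $d_i$ with $\HV(P'_i)\geq d_i(v_3\|P_i\|-\epsilon)$. The homomorphism from $\pi_1M$ onto the product of their deck groups defines a cover $M'$ of degree $d=\prod d_i$. It is the connected sum of $d/d_i$ copies of each $P'_i$ and some copies of $S^2\times S^1$. Signed volumes add under connected sum, and complex conjugation reverses their sign. Hence
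$$\HV(M')\geq d\,\sum_i\big(v_3\|P_i\|-\epsilon\big)=d\,\big(v_3\|M\|-s\epsilon\big).$$
This completes the proof. \qed

\section{Efficient virtual domination by graph manifolds}\label{Sec-maps}

In this section $M$ is a standard graph manifold. We turn solutions of linear inequalities into maps onto Seifert geometric manifolds. A virtual existence theorem for representations appears in \cite{DLW2}. Here we need maps, and we need a linear bound on the covering degree.

\subsection{Maps from vectors}

\begin{lemma}\label{map}
Let $N$ be a circle bundle of Euler number $\eta\neq0$ over a closed oriented surface $S$ with $\chi(S)<0$. Suppose that $z\in\R^V$ satisfies the following conditions.
\begin{enumerate}
\item Every functional $z_e$ is integral on $H_1(T_e;\Z)$.
\item $Ez=\eta\,\delta$, where $\delta\in\Z^V$ and $|\delta_v\,\chi(S)|\leq2g_v-2$ for all $v$.
\end{enumerate}
Then there is a map $f\colon M\to N$ with
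$$|\deg f|\cdot\SV(N)=4\pi^2\,\big(\chi(S)/\eta\big)^2\,|\la z,Ez\ra|.$$
\end{lemma}

\begin{proof}
Let $t\in\pi_1N$ be the central class of the fiber. By (2), the closed surface of genus $g_v$ maps to $S$ with either of the degrees $\pm\delta_v$. For $\delta_v\neq0$, such a map is a pinch followed by a covering. Lift the images of the standard generators to $\pi_1N$. The product of the commutators of the lifts is $t^{\pm\eta\delta_v}$. We choose the sign of the degree so that it equals $t^{(Ez)_v}$.

The group $\pi_1J_v$ is generated by the central element $f_v$, the handle generators and the curves $c_{v,e}$. The remaining relation says that the product of the commutators equals $\prod_ec_{v,e}$. Send the handle generators to the chosen lifts, $f_v$ to $t^{z_v}$, and $c_{v,e}$ to $t^{z_e(c_{v,e})}$. By (\ref{Euler}) the relation holds. On each torus the homomorphisms from the two sides are equal and have central image. So they extend to a homomorphism $\pi_1M\to\pi_1N$. It is induced by a map $f$, because $N$ is aspherical.

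Compose with the holonomy of $N$. The resulting representation has winding numbers $\pm(\chi(S)/\eta)z$, and the absolute value of its volume is $|\deg f|\cdot\SV(N)$. Now apply Theorem \ref{DLW-formula}.
\end{proof}

We say that a cover is \emph{trivial over the tori} if every elevation of a JSJ torus has degree one. For such a cover $E'=L$.

\begin{proposition}\label{virtual-map}
Let $N$ be Seifert geometric, and let $r$ be a positive integer. There is a constant $C=C(M,N,r)$ with the following property. Let $M'\to M$ be a finite cover which is trivial over the tori, and let $x\in\frac1r\Z^{V'}$ satisfy
$$|(E'x)_{v'}|\leq2g_{v'}-2\qquad\textrm{for all }v'.$$
Then there are a cover $M''\to M'$ of degree at most $C$ and a map $f\colon M''\to N$ with
$$|\deg f|\cdot\SV(N)=4\pi^2\,[M'':M']\cdot|\la x,E'x\ra|.$$
\end{proposition}

\begin{proof}
The Seifert volume of a Seifert geometric manifold is its geometric volume, so it is multiplicative under covers. We may therefore assume that $N$ is a circle bundle as in Lemma \ref{map}. Put
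$$k=r\,|\chi(S)|\prod_e|b_e|,$$
and fix a $k$-characteristic cover of $M$. Let $C$ be its degree, and let $M''$ be a component of its pull-back to $M'$. Then $M''\to M'$ is $k$-characteristic of degree at most $C$.

Put $z_{v''}=k\,(\eta/\chi(S))\,x_{v'}$. On each torus of $M''$, the functional of $z$ is the restriction of $(\eta/\chi(S))\,x_{e'}$ to $kH_1(T_{e'};\Z)$. It is integral by the choice of $k$.

Let $n$ be the degree of $\Sigma_{v''}\to\Sigma_{v'}$. Every boundary curve has degree $k$, so $k$ divides $n$. By (\ref{L}),
$$(E''z)_{v''}=\eta\,\delta_{v''},\qquad\textrm{where}\quad\delta_{v''}=n\,(E'x)_{v'}/\chi(S)\in\Z.$$
The Riemann--Hurwitz formula gives $|\delta_{v''}\chi(S)|\leq n(2g_{v'}-2)\leq2g_{v''}-2$. Finally,
$$\la z,E''z\ra=(\eta/\chi(S))^2\,[M'':M']\,\la x,E'x\ra.$$
Lemma \ref{map} now gives the map.
\end{proof}

\subsection{Covers from diagrams}
The next definition lets us prescribe part of a cover, with signs, and ignore the rest.

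\begin{definition}
A \emph{diagram} over $M$ consists of the following data.
\begin{itemize}
\item A finite set $I$ of \emph{nodes}, a map $i\mapsto v(i)\in V$, and positive integer \emph{weights} $m_i$.
\item For each edge $e=vw$, integers $n^e_{ij}=n^e_{ji}$, called \emph{links}, where $i$ lies over $v$ and $j$ lies over $w$.
\end{itemize}
We require $\sum_j|n^e_{ij}|\leq m_i$ for every node $i$ and every edge $e$ at $v(i)$. The difference between the two sides is the number of \emph{free slots} of $i$ along $e$. The \emph{size} of the diagram is $m=\sum m_i$. Its \emph{matrix} $A$ is given by
$$A_{ii}=m_ik_{v(i)},\qquad A_{ij}=-\sum_e n^e_{ij}/b_e\quad(i\neq j).$$
The diagram is \emph{connected} if the nonzero links connect all the nodes.
\end{definition}

\begin{lemma}\label{realize}
Consider a connected diagram of size $m$, and a vector $x\in\R^I$ with $|(Ax)_i|\leq2$ for all $i$. Then there are a cover $M'\to M$ of degree at most $2m+1$, trivial over the tori, and a vector $x'$ with entries among $0$ and the numbers $\pm x_i$, such that
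$$|(E'x')_{v'}|\leq2\ \textrm{ for all }v',\qquad\textrm{and}\qquad|\la x',E'x'\ra|\geq|\la x,Ax\ra|.$$
\end{lemma}

\begin{proof}
Let $J_v^{(n)}$ be the $n$-fold cyclic cover of $J_v$ dual to a nonseparating curve of $\Sigma_v$. It has $n$ homeomorphic lifts of each boundary torus. For each node $i$, take two copies $(i,+)$ and $(i,-)$ of $J_{v(i)}^{(m_i)}$. Let $W_v$ be the total degree of these pieces over $J_v$, and put $d=2m+1$. For each $v$, add one \emph{extra piece} $J_v^{(d-W_v)}$.

For an edge $e=vw$, glue the lifts of $T_e$ in three steps.
\begin{enumerate}
\item For each sign $\sigma$, glue $|n^e_{ij}|$ tori of $(i,\sigma)$ to tori of $(j,\sigma\sgn n^e_{ij})$. Let $p$ be the total number of pairs glued.
\item Glue the remaining $W_v-p$ tori of the pieces $(i,\pm)$ over $v$ to the extra piece over $w$. Do the same with $v$ and $w$ exchanged. This is possible since $W_v+W_w<d$.
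\item Each of the two extra pieces has $d-W_v-W_w+p$ tori left. Glue these to each other.
\end{enumerate}
We obtain a possibly disconnected cover of degree $d$.

Let $x'$ equal $\sigma x_i$ on $(i,\sigma)$, and $0$ on the extra pieces. By (\ref{L}), $E'x'$ equals $\sigma(Ax)_i$ on $(i,\sigma)$. It vanishes on each extra piece, because the contributions of $(i,+)$ and $(i,-)$ cancel. Hence $\la x',E'x'\ra=2\la x,Ax\ra$. Since the diagram is connected, the pieces $(i,\pm)$ lie in at most two components of the cover. One of these components is the required $M'$.
\end{proof}

All our surfaces have genus at least two. So Lemma \ref{realize} and Proposition \ref{virtual-map} combine to give the following.

\begin{corollary}\label{diagram-degree}
Given $N$ and $r$ as in Proposition \ref{virtual-map}, there is a constant $C$ such that
$$D_{M,N}(Cm)\cdot\SV(N)\geq4\pi^2\,|\la x,Ax\ra|$$
for every connected diagram of size $m$ and every $x\in\frac1r\Z^I$ with all $|(Ax)_i|\leq2$.
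\end{corollary}

\section{The virtual Seifert volume grows linearly, cubically or exponentially}\label{Sec-growth}

We divide standard graph manifolds into three types, using the matrices (\ref{H}). Matrices of this kind are familiar from the study of surfaces and metrics on graph manifolds \cite{Ne,BS}.
\begin{itemize}
\item \emph{Type I}: $V=V_+\cup V_-$, and both $H_+$ and $H_-$ are positive definite.
\item \emph{Type II}: $V=V_+$ or $V=V_-$, and the corresponding matrix is positive semidefinite and singular.
\item \emph{Type III}: all other cases.
\end{itemize}
For type I, put $\Lambda_\pm(M)=\la\chi_\pm,H_\pm^{-1}\chi_\pm\ra$ and $\Lambda(M)=\max\{\Lambda_+(M),\Lambda_-(M)\}$.

\begin{theorem}\label{types}
Let $M$ be a standard graph manifold, and let $N$ be Seifert geometric. Then $G_M$ and $D_{M,N}$ are linear in type I, cubic in type II, and exponential in type III. In type I,
$$\CSV(M)=\lim_{d\to\infty}\frac{G_M(d)}d=\SV(N)\lim_{d\to\infty}\frac{D_{M,N}(d)}d=4\pi^2\Lambda(M).$$
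\end{theorem}

By (\ref{domination}) we have $\SV(N)\,D_{M,N}\leq G_M$. So it suffices to bound $G_M$ from above and $D_{M,N}$ from below. We may reverse the orientation of $M$ whenever convenient.

\subsection{Type I}
\subsubsection{Upper bound}
Let $M'\to M$ have degree $d$, and let $x$ be as in (\ref{upper}). Write $Q(x)=\la x,Lx\ra$, and put
$$s_v=\Big(\frac1d\sum_{v'\mapsto v}d_{v'}x_{v'}^2\Big)^{1/2}.$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\sum_{v'\mapsto v}d_{v'}|x_{v'}|\leq d\,s_v,\qquad\sum_{e'\mapsto e}d_{e'}|x_{v'}x_{w'}|\leq d\,s_vs_w.
\end{equation}
Split $x=x_++x_-$ and $s=s_++s_-$ according to the sign of the charge. By (\ref{CS}),
$$Q(x_+)\geq d\la s_+,H_+s_+\ra,\qquad Q(x_-)\leq-d\la s_-,H_-s_-\ra\leq0,$$
and $\la x_+,Lx\ra\leq d\la\chi_+,s_+\ra$. Therefore
\begin{align*}
Q(x)&=2\la x_+,Lx\ra-Q(x_+)+Q(x_-)\\
&\leq d\,\big(2\la\chi_+,s_+\ra-\la s_+,H_+s_+\ra\big)\ \leq\ d\,\Lambda_+(M).
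\end{align*}
Symmetrically, $-Q(x)\leq d\,\Lambda_-(M)$. Hence $\SV(M')\leq4\pi^2d\,\Lambda(M)$.

\subsubsection{Lower bound}
We may assume that $\Lambda=\Lambda_+$. We first check that $\Lambda_+$ is multiplicative. In the rescaled coordinates, the matrices $H'_\pm$ of a cover are obtained from the two diagonal blocks of $L$ by replacing $k_v$ and $b_e$ with their absolute values. By (\ref{CS}) they are positive definite. The rescaled matrix $H'_+$ sends the lift of $H_+^{-1}\chi_+$ to the vector $(d_{v'}\chi_v)$, which is the rescaled $\chi'_+$. Thus $M'$ is of type I, and $\Lambda_+(M')=d\,\Lambda_+(M)$.

Fix $k$, and replace $M$ by a $k$-characteristic cover. Each $\Sigma_v$ now has at most $\chi_v/k$ boundary components. So the vector $\gamma=(2g_v-2)_{v\in V_+}$ satisfies $\gamma\geq(1-1/k)\chi_+$ entrywise. A positive definite matrix with nonpositive entries off the diagonal has an entrywise nonnegative inverse. Hence the rational vector $s=H_+^{-1}\gamma$ satisfies
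$$\la\gamma,s\ra\geq(1-1/k)^2\Lambda_+(M).$$

We build a possibly disconnected double cover, trivial over the tori. For $v\in V_+$, take two copies $(v,\pm)$ of $J_v$. For $v\in V_-$, take the single piece $J_v^{(2)}$. Along an edge $e=vw$ within $V_+$, glue $(v,\sigma)$ to $(w,\sigma\sgn b_e)$. Along the other edges, pair the lifts of the torus in any way.

Let $x$ equal $\sigma s_v$ on $(v,\sigma)$, and $0$ over $V_-$. Then $E'x$ equals $\sigma\gamma_v$ on $(v,\sigma)$, and it vanishes over $V_-$ by cancellation. So $\la x,E'x\ra=2\la\gamma,s\ra$. Apply Proposition \ref{virtual-map} to a suitable component. We obtain a cover $M''\to M$ and a map $f\colon M''\to N$ with
$$|\deg f|\cdot\SV(N)\geq4\pi^2\,[M'':M]\,(1-1/k)^2\Lambda_+(M).$$
By multiplicativity, this inequality also holds for the original $M$. The manifold $M''$ has positive first Betti number, so it has cyclic covers of every degree. It follows that
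$$\SV(N)\liminf_{d\to\infty}\frac{D_{M,N}(d)}d\geq4\pi^2(1-1/k)^2\Lambda(M).$$
Letting $k\to\infty$ proves Theorem \ref{types} in type I.

\subsection{Type II}
Assume that $V=V_+$. By the Perron--Frobenius theorem, the kernel of $H_+$ is spanned by a positive rational vector $s$. Thus
\begin{equation}\label{kernel}
k_vs_v=\sum_{e=vw}\frac{s_w}{|b_e|}\qquad\textrm{for all }v.
\end{equation}

\subsubsection{Upper bound}
Let $M'\to M$ have degree $d$, and let $x$ be as in (\ref{upper}). Put $u_{v'}=x_{v'}/s_v$. By (\ref{kernel}),
$$Q:=\la x,Lx\ra=\sum_{e'=v'w'}d_{e'}\,\frac{s_vs_w}{|b_e|}\,\big(u_{v'}-\sgn(b_e)\,u_{w'}\big)^2.$$
The coefficients are bounded below by a positive constant depending only on $M$. The constants $C_i$ below also depend only on $M$.

Choose a maximal tree in the JSJ graph of $M'$. Choose signs $\sigma_{v'}$ with $\sigma_{v'}\sigma_{w'}=\sgn b_e$ along the tree, and put $U_{v'}=\sigma_{v'}u_{v'}$. The tree has at most $|V|d$ vertices. By the Cauchy--Schwarz inequality, any two values of $U$ differ by at most $C_1\sqrt{dQ}$.

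Suppose that $\sigma_{v'}\sigma_{w'}=\sgn b_e$ on every edge. Then $(\sigma_{v'}s_v)$ lies in $\ker L$. Subtracting a multiple of it from $x$ changes neither $Lx$ nor $Q$, so we may assume that $U$ vanishes at some vertex. In the opposite case, some edge satisfies $|U_{v'}+U_{w'}|\leq C_1\sqrt Q$. In both cases $\max|x_{v'}|\leq C_2\sqrt{dQ}$. Therefore
$$Q\leq\max|x_{v'}|\cdot\sum_{v'}d_{v'}\chi_v\leq C_3\,d^{3/2}\sqrt Q.$$
Hence $Q\leq C_3^2d^3$, and $G_M(d)\leq4\pi^2C_3^2d^3$.

\subsubsection{Lower bound}
Scale $s$ so that $k_vs_v\leq1$ for all $v$. Consider the diagram with nodes $V\times\{1,\dots,n\}$, all of weight $3$. For each edge $e=vw$ and each pair with $|i-j|\leq1$, put the link $\sgn b_e$ between $(v,i)$ and $(w,j)$. This diagram is connected, and its size is $3n|V|$.

Put $h_j=j(n+1-j)$, so that $h_0=h_{n+1}=0$. Let $x_{(v,j)}=s_vh_j$. By (\ref{kernel}),
$$(Ax)_{(v,j)}=k_vs_v\,(2h_j-h_{j-1}-h_{j+1})=2k_vs_v\in(0,2].$$
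Consequently
$$\la x,Ax\ra=\frac{n(n+1)(n+2)}3\sum_vk_vs_v^2.$$
The denominators of $x$ are bounded independently of $n$. Corollary \ref{diagram-degree} gives $D_{M,N}(d)\geq cd^3$ for large $d$. This proves Theorem \ref{types} in type II.

\subsection{Type III}
The upper bound is (\ref{exp-upper}). For the lower bound, we first find a degenerate diagram with free slots.

\begin{lemma}\label{seed}
If $M$ is of type III, there is a connected diagram whose matrix $A_0$ annihilates a positive rational vector, and in which some node has at least three free slots along some edge.
\end{lemma}

\begin{proof}
If some $k_v$ vanishes, take one node of weight $3$ over $v$, with no links.

Otherwise $H_+$ or $H_-$ is not positive definite, and we may assume that it is $H_+$. Then the subgraph spanned by $V_+$ has a component $U$ whose block $K-B$ is not positive definite. Here $K$ is the diagonal matrix of charges, and $B$ is nonnegative and irreducible. The Perron--Frobenius eigenvalue $\mu$ of $K^{-1}B$ is at least $1$. We use $U$ as the set of nodes.

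Suppose that $\mu=1$. Then $K-B$ is positive semidefinite and annihilates a positive rational vector. Since $M$ is not of type II, we have $U\neq V$. Take all weights equal to $3$, and put the link $3\sgn b_e$ on each edge within $U$. Then $A_0=3(K-B)$, and there are three free slots along any edge leaving $U$.

Suppose that $\mu>1$. Choose a positive rational vector $s$ so close to the Perron--Frobenius eigenvector that
$$\mu_v:=\frac{(Bs)_v}{k_vs_v}>1\qquad\textrm{for all }v\in U.$$
Choose a positive integer $t$ such that every $t\mu_v$ is an integer and is at least $t+3$. Give $v$ the weight $t\mu_v$, and put the link $t\sgn b_e$ on each edge within $U$. Then $A_0s=0$, and every node has at least three free slots along each of its edges.
\end{proof}

Let $p$ and $e$ be the node and the edge provided by Lemma \ref{seed}. Let $w$ be the other end of $e$, and write $b=b_e$. Normalize the null vector $s$ by $s_p=1$.

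Take $n$ copies of the diagram, and let $p_j$ be the node $p$ in the $j$th copy. Add nodes $q_1,\dots,q_n$ of weight $3$ over $w$. Along $e$, put the link $1$ between $p_j$ and $q_j$, and the link $-2$ between $p_j$ and $q_{j+1}$ for $j<n$. The result is a connected diagram whose size is proportional to $n$.

Choose $\alpha_0=\pm1$ so that $\alpha_0k_wb\geq0$, and define
$$\alpha_j=2\alpha_{j-1}+3k_wb\,2^{n-j}\qquad(1\leq j\leq n).$$
Let $x$ equal $\alpha_js$ on the $j$th copy, and let $x_{q_j}=2^{n-j}$. The denominators of $x$ are bounded independently of $n$.

Since $A_0s=0$ and $x_{q_j}=2x_{q_{j+1}}$, the vector $Ax$ vanishes on all the copies, except at $p_n$. By the recursion it vanishes at $q_j$ for $j\geq2$. The two remaining entries are
$$(Ax)_{p_n}=-\frac1b,\qquad(Ax)_{q_1}=-\frac{2\alpha_0}b,$$
and both have absolute value at most $2$. Solving the recursion gives $\alpha_n=2^n\alpha_0+k_wb\,(4^n-1)$. Hence
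$$|\la x,Ax\ra|=\frac{|\alpha_n+2^n\alpha_0|}{|b|}\geq\frac{2^{n+1}}{|b|}.$$
Corollary \ref{diagram-degree} gives $D_{M,N}(d)\geq e^{cd}$ for large $d$. This completes the proof of Theorem \ref{types}. \qed

\subsection{The topological meaning of the types}
Suppose that there is a map $M_1\to M_2$ of nonzero degree. A component of the pull-back of a $d$-fold cover has degree at most $d$, and it maps to that cover with nonzero degree. Hence
\begin{equation}\label{monotone}
G_{M_1}\geq G_{M_2},\qquad D_{M_1,N}\geq D_{M_2,N}.
\end{equation}
If the map is an $m$-fold cover, then also $G_{M_2}(md)\geq G_{M_1}(d)$, and likewise for $D$. By Theorem \ref{types}, a standard graph manifold therefore has the same type as each of its finite covers.

Type I is identified by a theorem of Neumann, which reads as follows in our notation.

\begin{theorem}[Neumann \cite{Ne}]\label{Neumann}
A standard graph manifold is of type I if and only if none of its finite covers contains a closed embedded $\pi_1$-injective surface of negative Euler characteristic.
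\end{theorem}

\begin{lemma}\label{multitwist}
A standard graph manifold is of type II if and only if it is finitely covered by the mapping torus of a one-signed multitwist. If it is finitely covered by the mapping torus of any other multitwist, then it is of type III.
\end{lemma}

\begin{proof}
In the mapping torus of a multitwist, orient all the fibers in the direction of the suspension. Then $f_v-f_w=b_ec_{v,e}$, and the numbers $b_e$ are the exponents of the twists, up to one common sign. Any finite cover has a further cyclic cover which is again the mapping torus of a multitwist. By Lemma \ref{cover-formula}, the same signs occur in it. So we may assume that the mapping torus is standard. We then have $k_v=\sum_{e\ni v}1/b_e$, and
$$\la x,Ex\ra=\sum_{e=vw}\frac{(x_v-x_w)^2}{b_e}.$$

If all $b_e$ have the same sign, this shows that the type is II. Suppose that both signs occur. The matrix $E$ is singular. In type I it would be positive definite and negative definite on two complementary subspaces, hence nonsingular. So the type is not I. Moreover $|k_v|\leq\sum_{e\ni v}1/|b_e|$ for all $v$, with strict inequality somewhere. If $V=V_\pm$, the form of $H_\pm$ is therefore negative on the vector $(1,\dots,1)$. So the type is not II.

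Conversely, let $M$ be of type II, with $V=V_+$. After passing to a cover of degree at most two and reorienting some fibers, we may assume that all $b_e$ are positive. Then $Es=0$ for a positive rational vector $s$. By (\ref{Euler}), the functionals $s_e$ extend over every piece, and hence to a class in $H^1(M;\Q)$ which is positive on all the fibers. Such a class is dual to a fibration over the circle transverse to the Seifert fibers \cite[Section 4]{EN}. Its monodromy is periodic on each piece. So a finite cyclic cover is the mapping torus of a multitwist. The numbers $b_{e'}$ remain positive in this cover, so the multitwist is one-signed.
\end{proof}

\subsection{Proofs of Theorems \ref{main-seif}, \ref{main-formula} and \ref{main-degree}}
Theorem \ref{main-formula} is contained in Theorem \ref{types}. For the other two theorems, let $M$ be prime.

If $M$ carries one of the six geometries in Theorem \ref{main-seif}(1), then $G_M$ and $D_{M,N}$ vanish by Theorem \ref{known}(2).

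If $M$ is Seifert geometric, then $\SV(M')=[M':M]\,\SV(M)$ for all covers. The manifolds $M$ and $N$ have a common finite cover, namely a circle bundle of Euler number $\pm1$ over a surface of suitable genus. This cover and its cyclic covers give the asserted limits.

If $M$ is a non-geometric graph manifold, apply Theorem \ref{types}, Theorem \ref{Neumann} and Lemma \ref{multitwist} to a standard finite cover. The bounds descend to $M$ by (\ref{monotone}), the inequality following it, and the multiplicativity of $\CSV$.

If $\|M\|>0$, then $M$ falls under none of the first three cases of Theorem \ref{main-seif}. By a theorem of Sun \cite[Theorem 1.2]{Su2}, every closed oriented $3$-manifold is the target of a degree one map from a finite cover of $M$. Apply this to a graph manifold of type III, which exists by Lemma \ref{multitwist}. By (\ref{monotone}) and (\ref{exp-upper}), both $G_M$ and $D_{M,N}$ are exponential.

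Finally, let $M$ have prime factors $P_1,\dots,P_s$. It maps onto each factor with degree one, so $G_M\geq G_{P_i}$. A $d$-fold cover $M'$ is a connected sum of copies of $S^2\times S^1$ and of covers of the $P_i$, with total degree $d$ over each factor. Its Seifert volume is at most the sum of those of the summands. The functions $d$, $d^3$ and $e^{Cd}-1$ are superadditive, which gives the matching upper bound. In the linear case, $M$ has virtually positive first Betti number. Cyclic covers of nearly optimal covers then show that $G_M(d)/d$ converges to $\CSV(M)$. \qed

\section{On covering invariants}\label{Sec-covering}

The supremum in Theorem \ref{main-hyp} cannot in general be replaced by a maximum.

\begin{proposition}\label{not-attained}
Suppose that some JSJ torus of a closed oriented irreducible $3$-manifold $M$ has hyperbolic pieces on both sides. Then $\HV(M')<v_3\|M'\|$ for every finite cover $M'$.
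\end{proposition}

\begin{proof}
The hypothesis passes to $M'$. Suppose that a representation has volume $v_3\|M'\|$. By Lemma \ref{relative}, it restricts to a conjugate of the oriented holonomy on every hyperbolic piece. The two cusp shapes on the given torus are then proportional. This contradicts the proof of Lemma \ref{transverse}.
\end{proof}

The growth types give obstructions to maps between manifolds of zero simplicial volume.

\begin{corollary}
Let $f\colon M\to N$ be a map of nonzero degree between standard graph manifolds. Then the type of $N$ is at most the type of $M$. If $M$ is of type I, then
$$|\deg f|\leq\Lambda(M)/\Lambda(N).$$
In particular, no finite cover of the mapping torus of a one-signed multitwist maps with nonzero degree to the mapping torus of a multitwist with exponents of both signs.
\end{corollary}

\begin{proof}
Combine (\ref{monotone}), Theorem \ref{types}, Lemma \ref{multitwist}, and the domination property of $\CSV$ \cite[Section 6]{DLSW}.
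\end{proof}

Thurston asked for multiplicative invariants of graph manifolds \cite[Problem 3.16]{Ki}, and $\CSV$ was proposed as a candidate in \cite{DLSW}. By Theorems \ref{main-seif} and \ref{main-formula}, it is finite and nonzero exactly on those non-geometric graph manifolds which have no virtually embedded $\pi_1$-injective surface of negative Euler characteristic. On this class it is an explicit rational multiple of $\pi^2$.

Our results determine the constant only when the growth is linear. This leaves the following question.

\begin{problem}
In the cubic case, does $G_M(d)/d^3$ converge? In the exponential case, does $d^{-1}\log G_M(d)$ converge? If so, what are the limits?
\end{problem}

Regularity of the covers was used in Section \ref{Sec-hyp} to deform all elevations of a piece in the same way.

\begin{problem}
Does Proposition \ref{tower} hold for every sequence of finite covers whose injectivity radii tend to infinity?
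\end{problem}

\end{document}
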